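\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.1cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{Op}{Open problem}
\numberwithin{equation}{section}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\So}{\mathcal S}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\g}{\mathfrak g}
\newcommand{\X}{\mathfrak X}

\title{Control of rigid bodies and of the surrounding perfect fluid\\ by a single stirrer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
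\maketitle

\begin{abstract}
We study finitely many rigid bodies, none of them a solid of revolution, moving freely in a perfect incompressible fluid which fills a closed container in dimension $d=2$ or $3$. No fluid crosses the wall. The only control is a force applied to one additional small rigid ball. We prove that these $d$ scalar controls drive all the solids, whatever their number, exactly to prescribed positions and velocities in arbitrarily small time. They can simultaneously realize a prescribed volume-preserving displacement of the fluid particles, up to an arbitrarily small error. In dimension three, if the initial vorticity is not identically zero, they can instead bring the fluid velocity arbitrarily close in $L^2$ to any target. Thus the whole three-dimensional system is globally approximately controllable by three scalar controls, although Kelvin's theorem holds along every trajectory. The proof combines an impulsive strategy, a study of the holonomy of the Kirchhoff potentials, and the density in $L^2$ of isovortical fields.
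\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{The model}

Let $d\in\{2,3\}$ and let $\Omega\subset\R^d$ be a bounded connected open set with smooth boundary. It contains a perfect incompressible fluid of density one, $N\geq0$ rigid bodies, called the \emph{free solids}, and a rigid ball of radius $\rho$ and mass $m>0$, called the \emph{stirrer}.

Each free solid is the closure of a bounded smooth domain with connected boundary, and has a positive continuous density $\varrho$. We assume that
\begin{equation}\label{nosym}
\text{no free solid is invariant under a nontrivial one-parameter group of rotations.}
\end{equation}
In the plane this only excludes disks. The positions of the free solids are described by $q\in SE(d)^N$. They occupy a set $\So(q)$, and we put $\Omega_q=\Omega\setminus\So(q)$. Their velocity $\xi$ belongs to the space $\mathfrak r$ of $N$-tuples of rigid vector fields. We regard the elements of $\mathfrak r$ as vector fields on $\So(q)$. The center of the stirrer is $h$. We write $b=(q,h)$ and $b'=(\xi,h')$. The fluid occupies the connected set
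$$\F(b)=\Omega_q\setminus\overline B(h,\rho),$$
whose outward unit normal is $n$.

The velocity $u$ and the pressure $\pi$ satisfy
\begin{gather}
\partial_tu+(u\cdot\nabla)u+\nabla\pi=0,\qquad \div u=0\quad\text{in }\F(b(t)),\label{euler}\\
u\cdot n=0\ \text{on }\partial\Omega,\qquad u\cdot n=\xi\cdot n\ \text{on }\partial\So(q),\qquad u\cdot n=h'\cdot n\ \text{on }\partial B(h,\rho).\label{bc}
\end{gather}
The free solids feel only the pressure, while a force $f(t)\in\R^d$ acts in addition on the stirrer:
\begin{gather}
\frac{d}{dt}\int_{\So(q)}\varrho\,\xi\cdot\zeta\,dx=\int_{\partial\So(q)}\pi\,\zeta\cdot n\,d\sigma\quad\text{for all }\zeta\in\mathfrak r,\label{newton}\\
mh''=\int_{\partial B(h,\rho)}\pi\,n\,d\sigma+f.\label{force}
\end{gather}
A \emph{state} is a triple $(b,b',u)$ in which $u\in L^2(\F(b))$ is divergence free and satisfies \eqref{bc}. It is \emph{smooth} if $u\in C^\infty(\overline{\F(b)})$. By a \emph{solution} we always mean a smooth solution without collision. Its particle flow is denoted by $\varphi_t:\overline{\F(b(0))}\to\overline{\F(b(t))}$.

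\subsection{The control problem and the main results}

Glass, Kolumb\'an and Sueur \cite{GKS} steer one solid in a planar irrotational flow by injecting and withdrawing fluid through a part of the wall. They raise the question of reducing the number of controls, and they point to Kelvin's theorem as an obstacle to controlling the fluid as well. Here the container is closed and the only control is $f$. We ask for the control of the solids and of the fluid together.

For $\delta>0$, let $\mathcal Q_\delta$ be the set of positions in which the free solids lie in $\Omega$, at distance larger than $\delta$ from each other and from $\partial\Omega$. Set
$$\B=\{(q,h):\ q\in\mathcal Q_\delta,\ h\in\Omega_q,\ \dist(h,\partial\Omega_q)>2\rho\}.$$
For small $\rho$, the connected components of $\B$ correspond to those of $\mathcal Q_\delta$. Given a smooth initial state with $b_0\in\B$, let $T_*$ be the supremum of the times $T$ such that, for at least one control, there is a solution on $[0,T]$ with $b(t)\in\B$. One always has $T_*>0$. Our main result is the following.

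\begin{theorem}\label{main}
Let $d=3$ and $\delta>0$. There is $\rho_0>0$, depending only on $\Omega$, on the free solids and on $\delta$, such that the following holds for $0<\rho<\rho_0$.

Let $(b_0,b_0',u_0)$ be a smooth state with $\curl u_0\not\equiv0$, and let $(b_1,b_1',u_1)$ be any state, with $b_0$ and $b_1$ in the same connected component of $\B$. For every $T\in(0,T_*)$ and every $\eps>0$, there are a control $f\in C^\infty([0,T];\R^3)$ and a solution of \eqref{euler}--\eqref{force} starting from $(b_0,b_0',u_0)$ such that
$$(b,b')(T)=(b_1,b_1')\qquad\text{and}\qquad\|u(T)-u_1\|_{L^2(\F(b_1))}<\eps.$$
\end{theorem}

The stirrer is chosen before the data, the time and the accuracy. The second result holds in both dimensions and needs no assumption on the vorticity.

\begin{theorem}\label{lagr}
Let $d\in\{2,3\}$ and $\delta>0$. There is $\rho_0>0$, depending only on $\Omega$, on the free solids and on $\delta$, such that the following holds for $0<\rho<\rho_0$.

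Let $(b_0,b_0',u_0)$ be a smooth state and $\Gamma:[0,1]\to\B$ a smooth path from $b_0$ to $b_1$. Let $\theta_s:\overline{\F(b_0)}\to\overline{\F(\Gamma(s))}$ be a smooth family of volume-preserving diffeomorphisms with $\theta_0=\id$. For every $b_1'$, every $T\in(0,T_*)$, every compact set $K\subset\F(b_0)$, every $k\in\mathbb N$ and every $\eps>0$, there are a control $f\in C^\infty([0,T];\R^d)$ and a solution starting from $(b_0,b_0',u_0)$ such that
$$(b,b')(T)=(b_1,b_1')\qquad\text{and}\qquad\|\varphi_T-\theta_1\|_{C^k(K)}<\eps.$$
\end{theorem}

\begin{remark}\label{time}
If $\rho<\rho_0$ and $\curl u_0$ vanishes near $\partial\F(b_0)$, then $T_*=+\infty$. For such data the stirrer can therefore prevent any blow-up, and both theorems hold for all $T>0$. This is proved in Section~\ref{sec-red}.
\end{remark}

\begin{remark}
The assumption on the vorticity in Theorem~\ref{main} is necessary, since an irrotational flow remains irrotational. The theorem is false for $d=2$, where $\|\curl u\|_{L^\infty}$ is conserved. Exact controllability of the fluid is impossible, since vortex lines keep their topology. Finally, \eqref{nosym} cannot simply be dropped: a homogeneous solid of revolution keeps its spin about its axis.
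\end{remark}

\noindent{\bf References.}
The result of \cite{GKS} was extended in \cite{GKS2} to the exact tracking of trajectories by several solids in a planar flow with vorticity. The control there is still a flux through the wall. It takes values in a finite-dimensional space which depends on the solids and on $\delta$, and the three-dimensional case is left open. Viscous fluids are considered in \cite{K1,K2}.

For a fluid alone, exact controllability by inflow and outflow is due to Coron \cite{Coron} for $d=2$ and to Glass \cite{Glass} for $d=3$. With the same controls, Glass and Horsin \cite{GH2,GH3} prescribe approximately the image of a curve or of a surface by the flow. These controls are infinite-dimensional and they exchange fluid with the exterior. Approximate controllability of the Euler equations by finitely many body forces is studied in \cite{AS,Ner,Rod}. Such forces create vorticity, and in \cite{AS,Ner} they act on the whole torus. Agrachev \cite[Problem VII]{Agr} asked for forces which are both finite-dimensional and localized. Our actuator has both features, but it is of a different kind: it moves, and it changes the circulation along no material loop. Stirring a perfect fluid with rods is known to produce exponential stretching, see \cite{Boy}.

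We use several ideas from these works. The alternation of impulses and geodesic-type arcs, the use of Bernoulli's pressure to produce the impulses, and the conical hull argument of Section~\ref{sec-loop} come from \cite{GKS}. The time rescaling around a controllable loop is Coron's return method \cite{Coron}. The attraction exerted by a vibrating sphere is classical \cite{Lamb}, as is the drift of particles in a potential flow \cite{Darwin}. For the interpretation of the Kirchhoff potentials as a connection, see \cite{VKM}.

\subsection{Open problems}

Our proof gives no bound on the size of $f$. It also lets the stirrer travel through the container and come close to the solids.

\begin{Op}
Do the theorems hold for a stirrer of arbitrary size and shape, or for a stirrer confined to a small region?
\end{Op}

\begin{Op}
Is $T_*=+\infty$ when the initial vorticity does not vanish near the boundary?
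\end{Op}

\begin{Op}
Does Theorem~\ref{main} hold for the Navier--Stokes equations with the no-slip condition?
\end{Op}

\subsection{Plan of the paper and main ideas of the proof}

In Section~\ref{sec-ref} we write Newton's equations as a differential equation in which the vorticity enters as a perturbation. If the stirrer moves very fast, this perturbation is negligible, and the vorticity is carried by a potential flow. In Section~\ref{sec-red} we use this to reduce the theorems to three propositions.

The first one says that the free solids can be treated as if they were actuated. A small ball vibrating near a solid pulls it along the normal. By visiting finitely many points, the stirrer can thus give any momentum to all the solids. Running such a round trip forwards and then backwards puts every fluid particle back in its place, and a small perturbation of this loop acts as an impulse. This is the subject of Sections~\ref{sec-track}--\ref{sec-loop}.

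The second one says that, when the solids are held fixed, closed loops of the stirrer generate approximately all compactly supported volume-preserving deformations of the fluid, up to finitely many integral constraints. In Section~\ref{sec-stir} we check pointwise conditions on the Lie brackets of the Kirchhoff fields, using a ball in the whole space and a ball near a flat wall. In Section~\ref{sec-dens} we show that these conditions imply density. The key fact is that the orthogonal projection onto the Lie algebra is a pseudodifferential operator.

The third one, proved in Section~\ref{sec-orb}, says that in dimension three the fields obtained from a rotational field by volume-preserving transport are dense in $L^2$. Deforming the fluid in a thin layer creates a vortex sheet of essentially arbitrary strength, and such sheets span the energy space.

\section{Reformulation of the equations}\label{sec-ref}

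Since $f$ appears only in \eqref{force}, we take the smooth path $h$ as the control and define $f$ by \eqref{force} afterwards.

\subsection{The momentum of the free solids}

For $\zeta\in\mathfrak r$ and $\ell\in\R^d$, the Kirchhoff potentials $\Phi_\zeta(b,\cdot)$ and $\Phi_\ell(b,\cdot)$ are the harmonic functions on $\F(b)$ with zero mean such that $\partial_n\Phi_\zeta=\zeta\cdot n$ on $\partial\So(q)$ and $\partial_n\Phi_\ell=\ell\cdot n$ on $\partial B(h,\rho)$, the normal derivatives being zero on the rest of the boundary. They are smooth in $(b,x)$ up to the boundary, and we extend them smoothly to all $x\in\R^d$. Every velocity field decomposes as
$$u=\nabla\Phi+v,\qquad\Phi=\Phi_\xi+\Phi_{h'},$$
where $v$ is divergence free and tangent to $\partial\F(b)$.

For a bounded smooth domain $M$, set $\mathcal H(M)=L^2(M;\R^d)/\nabla H^1(M)$. The Leray projection $\mathbb P$ identifies this space with the divergence-free fields tangent to $\partial M$. We write $[u]$ for the class of $u$. Diffeomorphisms act on classes as they do on $1$-forms. The Euler equation is then equivalent to Kelvin's theorem:
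\begin{equation}\label{kelvin}
[u(t)]=(\varphi_t)_*[u(0)].
\end{equation}

Define the momentum $p\in\mathfrak r^*$ by
\begin{equation}\label{defp}
p\cdot\zeta=\int_{\So(q)}\varrho\,\xi\cdot\zeta\,dx+\int_{\F(b)}\nabla\Phi\cdot\nabla\Phi_\zeta\,dx.
\end{equation}
Thus $p=\mathcal M(b)\xi+\mathcal C(b)h'$, where $\mathcal M$ and $\mathcal C$ are smooth and $\mathcal M$ is positive definite.

\begin{lemma}
Given \eqref{euler} and \eqref{bc}, equation \eqref{newton} is equivalent to
\begin{equation}\label{ode}
p'\cdot\zeta=\int_{\partial\So(q)}\Big((\zeta\cdot\nabla\Phi)\,\partial_n\Phi-\frac12|\nabla\Phi|^2\,\zeta\cdot n\Big)d\sigma+\int_{\F(b)}\nabla^2\Phi_\zeta\,(v,\,v+2\nabla\Phi)\,dx,\qquad\zeta\in\mathfrak r.
\end{equation}
\end{lemma}

\begin{proof}
By Green's formula, the right-hand side of \eqref{newton} equals $-\int_\F(\partial_tu+u\cdot\nabla u)\cdot\nabla\Phi_\zeta$. The terms without $v$ give $-\int_{\partial\So}(\partial_t\Phi+\frac12|\nabla\Phi|^2)\,\zeta\cdot n$. For the others we use
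$$\int_\F\partial_tv\cdot\nabla\Phi_\zeta=-\int_{\partial\F}(v\cdot\nabla\Phi_\zeta)\,u\cdot n,\qquad
\int_\F(u\cdot\nabla u)\cdot\nabla\Phi_\zeta=\int_{\partial\F}(u\cdot\nabla\Phi_\zeta)\,u\cdot n-\int_\F\nabla^2\Phi_\zeta(u,u).$$
The first identity follows by differentiating $\int_\F v\cdot\nabla\Phi_\zeta=0$. The boundary terms containing $v$ cancel, which leaves the last term of \eqref{ode}. Finally, the last integral in \eqref{defp} equals $\int_{\partial\So}\Phi\,\zeta\cdot n=-\int_\So\zeta\cdot\nabla\Phi$. Its time derivative is $\int_{\partial\So}\big(\partial_t\Phi\,\zeta\cdot n+(\zeta\cdot\nabla\Phi)\partial_n\Phi\big)$.
\end{proof}

\subsection{The potential system and its perturbations}

When $v=0$, we obtain an ordinary differential equation for $(q,p)$, driven by $h$. We call it the \emph{potential system}. Like the full system, it is invariant under linear changes of time, including time reversal.

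For any Lipschitz path $\Gamma$ of collision-free configurations, whether or not it solves this system, let $\psi_\Gamma$ be the final value of the flow of the associated field $\nabla\Phi$. We call it the \emph{transport} along $\Gamma$. It is a volume-preserving diffeomorphism between the initial and final fluid domains. It does not depend on the parametrization, and reversing the path inverts it. If $\Gamma_j\to\Gamma$ uniformly with bounded Lipschitz constants, then $\psi_{\Gamma_j}\to\psi_\Gamma$ in $C^\infty$. This follows from Ascoli's theorem, because $\nabla\Phi$ is linear in the velocity.

The next lemma is a variant of the classical Cauchy theory, for which see \cite{GST,HST}.

\begin{lemma}\label{pert}
Fix a solution of the potential system on $[0,1]$. Suppose that the smooth path $h$ (in $C^1$) and the initial value of $(q,p)$ are close enough to those of this solution, and that $v(0)$ is smooth and small enough in $H^4$. Then the full system has a unique solution on $[0,1]$, and $(q,p)(1)$ depends continuously on $h$.

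As $v(0)\to0$ in $C^\infty$, the difference between $(q,p,\varphi_t)$ and its value for $v(0)=0$ tends to zero, uniformly with respect to $t$ and to the other data. For $\varphi_t$, the convergence holds in $C^\infty(\overline{\F(b(0))})$.
\end{lemma}

\begin{proof}
Let $M=\F(b(0))$ and $\eps=\|v(0)\|_{H^4}$. Consider the fields $w\in C([0,1];L^2(M))$ which are divergence free, tangent to $\partial M$, and bounded by $L\eps\leq1$ in $H^4$.

Given $w$, solve \eqref{ode} with $v=\psi_*w$, coupled with $\partial_t\psi=\nabla\Phi\circ\psi$ and $\psi_0=\id$. After the change of variables $x=\psi(y)$, the last integral in \eqref{ode} is a smooth function of $b$, $b'$, $\psi\in C^1(\overline M)$ and $w\in L^2(M)$. We thus have a differential equation in a Banach space. Its solution exists on $[0,1]$, is close to the given one, and is Lipschitz with respect to $w\in C([0,1];L^2)$. Moreover $\psi$ is bounded in every $C^k$.

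Let $\eta_t$ be the flow of $w$. Let $\beta$ be the push-forward of the $1$-form $v(0)$ by $\eta_t$, and put $\widehat w=\psi^*\mathbb P\psi_*\beta$. The form $d\beta$ is transported by $w$, so $\|\beta\|_{L^2}+\|d\beta\|_{H^3}\leq C\eps$. The div--curl estimate gives $\|\widehat w\|_{H^4}\leq C'\eps$ with $C'$ independent of $L$. We take $L=C'$.

For two fields $w_1,w_2$ we have, modulo exact forms,
$$(\partial_t+\mathcal L_{w_1})(\beta_1-\beta_2)=-i_{w_1-w_2}d\beta_2,\qquad\|d\beta_2\|_{L^\infty}\leq C\eps,$$
where $\mathcal L$ is the Lie derivative. The operator $\psi^*\mathbb P\psi_*$ is the Leray projection for the pulled-back metric, so it depends on $\psi\in C^1$ in a Lipschitz way as an operator on $L^2$. Hence $w\mapsto\widehat w$ has Lipschitz constant $O(\eps)$ in $C([0,1];L^2)$. Its fixed point depends continuously on $h$. The field $u=\nabla\Phi+\psi_*w$ has the flow $\psi_t\circ\eta_t$ and satisfies \eqref{kelvin} and \eqref{ode}.

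For $k\geq3$, the transport estimate
$$\frac d{dt}\|d\beta\|_{H^k}\leq C_k\big(\|w\|_{H^4}\|d\beta\|_{H^k}+\|w\|_{H^{k+1}}\|d\beta\|_{H^3}\big)$$
and Gronwall's lemma bound all the iterates starting from $w=0$ by $C_k'\|v(0)\|_{H^{k+1}}$ in $H^{k+1}$. This gives the smoothness and the last assertion.
\end{proof}

Apply the lemma near a state of rest and rescale time. This shows that $T_*>0$. For a fixed $b_0$, the resulting lower bound depends only on bounds for $|b_0'|$ and $\|u_0\|_{H^4}$.

\section{Reduction to the potential case}\label{sec-red}

\begin{definition}
A \emph{maneuver} is a solution of the potential system on a compact time interval for which $b$ is constant near both ends. A solution of the potential system is \emph{regular} if there are finitely many smooth functions $k_i$, compactly supported in the interior of the time interval, such that the final value of $(q,p)$ for the control $h+\sum z_ik_i$ is a submersion in $z$ at $z=0$.
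\end{definition}

Maneuvers can be reversed and concatenated. A concatenation is regular as soon as one piece is, since the flow of a differential equation is a local diffeomorphism.

For a bounded smooth domain $M$, let $\X(M)$ be the Lie algebra of smooth divergence-free fields on $\overline M$ which are tangent to $\partial M$. Set
$$\X_c(M)=\begin{cases}\{\curl A:\ A\in C_c^\infty(M;\R^3)\}&\text{if }d=3,\\ \{\nabla^\perp A:\ A\in C_c^\infty(M),\ \int_MA=0\}&\text{if }d=2.\end{cases}$$
Let $\D(M)$ be the group of time-one maps of smooth, compactly supported, time-dependent fields with values in $\X_c(M)$. We will use the following observation.
\begin{equation}\label{cutoff}
\parbox{0.86\textwidth}{If $\chi_s$ is a volume-preserving isotopy of $\overline M$ with $\chi_0=\id$, and $K\subset M$ is compact, then some isotopy in $\D(M)$ coincides with $\chi_s$ near $K$.}
\end{equation}
Indeed, the generator of $\chi_s$ has zero flux through each component of $\partial M$, so it has a vector potential or a stream function. We cut this off away from the set swept by a neighborhood of $K$. For $d=2$ we also correct its mean outside this set.

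The theorems rest on the following three propositions. From now on $\delta$ is fixed, and ``small $\rho$'' refers to a threshold depending only on $\Omega$, the free solids and $\delta$.

\begin{proposition}\label{track}
For small $\rho$ and every piecewise smooth path $\Gamma$ in $\B$, there are regular maneuvers with the same endpoints as $\Gamma$ whose transports converge to $\psi_\Gamma$ in $C^\infty$.
\end{proposition}

\begin{proposition}\label{stir}
For small $\rho$ and every $b\in\B$, each element of $\D(\F(b))$ is a limit in $C^\infty(\overline{\F(b)})$ of transports along loops in $\B$ which are based at $b$ and along which $q$ is constant.
\end{proposition}

\begin{proposition}\label{orbit}
Let $M\subset\R^3$ be a bounded connected smooth domain, and let $\alpha$ be a smooth $1$-form on $\overline M$ with $d\alpha\not\equiv0$. Then $\{[g^*\alpha]:g\in\D(M)\}$ is dense in $\mathcal H(M)$.
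\end{proposition}

We first draw a consequence of Propositions~\ref{track} and~\ref{stir}.

\begin{lemma}\label{reach}
Let $\rho$ be small. Consider a solution on $[0,T]$, with configuration $\bar b$ and flow $\bar\varphi$, and a piecewise smooth path $\Gamma$ in $\B$ from $\bar b(T)$ to $b_1$. Let $g\in\D(\F(b_1))$ and let $b_1'$ be arbitrary. There are solutions on $[0,T]$, equal to the given one near $t=0$, such that $(b,b')(T)=(b_1,b_1')$ and such that their flows at time $T$ converge to $g\circ\psi_\Gamma\circ\bar\varphi_T$ in $C^\infty$.
\end{lemma}

\begin{proof}
By Propositions~\ref{stir} and~\ref{track}, the map $g\circ\psi_\Gamma$ is a limit of transports of regular maneuvers from $\bar b(T)$ to $b_1$. Fix such a maneuver on $[0,1]$, with control $h_*$ and transport $\psi$. It suffices to approximate $\psi\circ\bar\varphi_T$. After discarding some of the $k_i$, we may assume that $z\mapsto(q,p)(1)$ is a local diffeomorphism at $0$.

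Keep the given solution until time $T-\tau$. On $[T-\tau,T]$, use the time $s=(t-T+\tau)/\tau$, which multiplies all velocities by $\tau$. Write $b_1=(q_1,h_1)$ and $b_1'=(\xi_1,\ell_1)$. Take the control
$$h(s)=h_*(s)+\sum z_ik_i(s)+r_\tau(s),$$
where $r_\tau=\bar h(T-\tau+\tau s)-\bar h(T)$ near $s=0$, $r_\tau=\tau(s-1)\ell_1$ near $s=1$, and $r_\tau\to0$ in $C^\infty$. The whole path of the stirrer is then smooth and has the required final position and velocity.

In the new variables, the initial values of $p$ and $v$ are $O(\tau)$. By Lemma~\ref{pert}, the map $z\mapsto(q,p)(1)$ is continuous, and it converges uniformly near $0$ to the local diffeomorphism above. By Brouwer's theorem it takes the value $\big(q_1,\tau\mathcal M(b_1)\xi_1+\tau\mathcal C(b_1)\ell_1\big)$ at some point $z_\tau\to0$. Lemma~\ref{pert} also gives the convergence of the flows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
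Since $T<T_*$, there is a solution on $[0,T]$ with $\bar b(t)\in\B$. Join $\bar b(T)$ to $b_1$ by a path $\Gamma$ in $\B$. The $1$-form $\alpha=(\psi_\Gamma\circ\bar\varphi_T)_*u_0$ is not closed. By Proposition~\ref{orbit}, there is $g\in\D(\F(b_1))$ with $\|[g_*\alpha]-[u_1]\|<\eps$. For the solutions given by Lemma~\ref{reach}, $[u(T)]$ tends to $[g_*\alpha]$ by \eqref{kelvin}. The potential parts of $u(T)$ and $u_1$ coincide, since they are determined by $(b_1,b_1')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lagr}]
Take a solution on $[0,T]$ as before, and let $\bar\psi_t$ be the transport along $\bar b|_{[0,t]}$. We apply Lemma~\ref{reach} to the path which follows $\bar b$ backwards and then $\Gamma$. The limit flows are the maps $g\circ\chi$, where $\chi=\psi_\Gamma\circ\bar\psi_T^{-1}\circ\bar\varphi_T$. Both $\bar\psi_T^{-1}\circ\bar\varphi_T$ and $\psi_\Gamma^{-1}\circ\theta_1$ are joined to the identity by volume-preserving isotopies of $\overline{\F(b_0)}$. The same is then true of $\theta_1\circ\chi^{-1}$ on $\overline{\F(b_1)}$. By \eqref{cutoff}, we can choose $g$ such that $g\circ\chi=\theta_1$ near $K$.
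\end{proof}

\begin{proof}[Proof of Remark~\ref{time}]
The vorticity remains compactly supported along any solution. By Lemma~\ref{reach} we can reach some state $(b_0,0,\alpha)$. There is $\tau>0$ such that every smooth state $(b_0,0,\alpha')$ with $\|\alpha'-\alpha\|_{H^4}<1$ has a solution on $[0,\tau]$ which stays in $\B$, with $h$ constant.

Suppose that $d\alpha'$ has compact support. By \eqref{cutoff}, choose an isotopy $g_t$ in $\D(\F(b_0))$ equal to $\chi_t=\bar\psi_t^{-1}\circ\bar\varphi_t$ near this support. The isotopy $g_t^{-1}\circ\chi_t$ is the identity there, so it preserves $[\alpha']$ by Cartan's formula. Lemma~\ref{reach} therefore brings us, at time $\tau$, to a state $(b_0,0,\alpha'')$ with $\alpha''$ as close to $\alpha'$ in $H^4$ as we wish. This step can be repeated indefinitely. The junctions are smooth because $h$ is constant near them.
\end{proof}

\section{Reduction to one controllable loop. Proof of Proposition~\ref{track}}\label{sec-track}

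If $N=0$, every path can be parametrized as a maneuver and there is nothing to prove. Otherwise we use the following result, proved in Section~\ref{sec-loop}.

\begin{proposition}\label{loop}
For small $\rho$ and every $b\in\B$, there is a regular maneuver from $b$ to $b$ whose transport is the identity.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{track} from Proposition~\ref{loop}]
Fix a smooth function $\vartheta$ on $[0,1]$, equal to $0$ near $0$ and to $1$ near $1$. An \emph{arc} is a solution of the potential system with $h(t)=h(0)+\vartheta(t)\ell$ and an arbitrary initial velocity $\xi(0)$.

The differential at $0$ of the map $(\xi(0),\ell)\mapsto b(1)$ is $(\xi,\ell)\mapsto(\xi-\mathcal M^{-1}\mathcal C\ell,\ell)$, which is invertible. So two nearby configurations are joined by an arc whose speed is bounded by a constant times their distance, locally uniformly. Subdivide $\Gamma$ and replace each piece by such an arc. As the mesh tends to zero, the resulting paths converge uniformly to $\Gamma$ with bounded Lipschitz constants. Their transports converge to $\psi_\Gamma$.

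It remains to approximate the transport of one arc, going from $(b_-,p_-)$ to $(b_+,p_+)$ with $b_\pm\in\B$. Slow it down by a factor $\eps$. Its transport does not change, and its end momenta become $\eps p_\pm$. By the implicit function theorem, an $O(\eps)$ perturbation of the loop of Proposition~\ref{loop} at $b_-$ leads from $(b_-,0)$ to $(b_-,\eps p_-)$. Likewise, a perturbation of the loop at $b_+$ leads from $(b_+,\eps p_+)$ to $(b_+,0)$. These two solutions are regular and their transports tend to the identity. Together with the slowed arc, they form a regular maneuver from $b_-$ to $b_+$.
\end{proof}

\section{The Kirchhoff potentials of a small ball}\label{sec-small}

We first take $\rho$ as the unit of length. A \emph{container} is then either a half-space or a set $\rho^{-1}\Omega_q$ with $q\in\mathcal Q_{\delta/2}$ and $\rho\leq1$, up to translation. The \emph{height} of the stirrer is the distance from $h$ to the wall of the container. In a half-space, and in $\R^d$, $\Phi_\ell$ denotes the solution of finite energy.

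\begin{lemma}\label{conv}
Let $D_j$ be a sequence of half-spaces, or a sequence of bounded containers with $\rho_j\to0$. Let the stirrer be centered at $0$, with height $a_j\geq3/2$. Along a subsequence, $D_j$ converges smoothly on compact sets to a domain $D_\infty$, which is $\R^d$ if $a_j\to\infty$ and a half-space if $a_j$ is bounded.

Let $U_j$ be any derivative in $(h,x)$ of $\nabla\Phi_\ell$ in $D_j$, taken at $h=0$. Then $U_j\to U_\infty$ uniformly on bounded sets, up to the boundary, and
$$\lim_{R\to\infty}\limsup_{j\to\infty}\Big(\sup_{|x|\geq R}|U_j|+\int_{\partial D_j\cap\{|x|\geq R\}}|U_j|^2\,d\sigma\Big)=0.$$
\end{lemma}

\begin{proof}
The convergence of the domains holds because the sets $\Omega_q$ are uniformly smooth. Let $B=B(0,1)$, and let $\theta$ be a cutoff function equal to $1$ near $\overline B$ and supported in $B(0,5/4)$. For small $h$, pull back by $x\mapsto x+\theta(x)h$. The potential becomes the solution $\phi_j$ of
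$$\int_{D_j\setminus B}A(h,x)\nabla\phi_j\cdot\nabla\chi\,dx=\int_{\partial B}\chi\,\ell\cdot n\,d\sigma\quad\text{for all }\chi\text{ of finite energy}.$$
Here $A$ is independent of $j$, analytic in $h$, and equal to the identity if $h=0$ or $|x|\geq5/4$. The right-hand side is bounded by $C\|\nabla\chi\|_{L^2(1<|x|<5/4)}$, since $\ell\cdot n$ has zero mean. By the Lax--Milgram lemma, $\nabla\phi_j$, extended by zero, is a holomorphic function of $h$ with values in $L^2(\R^d)$. It is bounded uniformly in $j$ on a fixed complex neighborhood of $0$.

For real $h$, every weak limit solves the problem in $D_\infty$, because functions with bounded support are dense in the energy space modulo constants. Taking $\chi=\phi_j$ shows that the energies converge. So the convergence is strong in $L^2(\R^d)$. By Vitali's theorem, the derivatives in $h$ also converge strongly. In particular their $L^2$ tails are uniformly small. The conclusions now follow from local elliptic estimates on sets of unit size, which hold uniformly in $j$ up to the boundary.
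\end{proof}

For the next lemma we return to the original units.

\begin{lemma}\label{suction}
Let $\rho\to0$, with $q\in\mathcal Q_{\delta/2}$ and $\dist(h,\partial\Omega_q)=a\rho$, where $a\geq3/2$.
\begin{enumerate}[(i)]
\item For $|\ell|=1$, the measure $\frac12\rho^{1-d}|\nabla\Phi_\ell|^2d\sigma$ on $\partial\Omega_q$ has bounded mass. It tends to $0$ if $a\to\infty$. If $q\to\bar q$, $a\to\bar a<\infty$, $h\to x\in\partial\Omega_{\bar q}$ and $\ell\to n(x)$, it tends to $c(\bar a)\delta_x$, where $c$ is a positive continuous function.
\item Uniformly in $b$, we have $\|\nabla\Phi_\zeta\|_{L^2(\partial\So)}\leq C|\zeta|$, $\mathcal C(b)=O(\rho^d)$ and $\mathcal M(b)-\mathcal M^0(q)\to0$, where $\mathcal M^0$ is the inertia matrix in the absence of the stirrer.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from Lemma~\ref{conv}. The number $c(a)$ is the integral of $\frac12|\nabla\Phi_n|^2$ over the flat wall. It is positive, since otherwise $\Phi_n$ would be constant by unique continuation.

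For (ii), write $\Phi_\zeta=\Phi_\zeta^0+r$, where $\Phi^0_\zeta$ is the potential in $\Omega_q$. The Neumann data of $r$ vanish on $\partial\Omega_q$. On the sphere they have zero mean and are $O(|\zeta|)$. The trace and Poincar\'e inequalities on the annulus $\rho<|x-h|<5\rho/4$ give $\|\nabla r\|_{L^2}\leq C\rho^{d/2}|\zeta|$. Elliptic estimates at scale $\rho$ then give $\|\nabla r\|^2_{L^2(\partial\So)}\leq C\rho^{d-1}|\zeta|^2$. This proves the first and third claims. The same inequalities give $\mathcal C\ell\cdot\zeta=\int_{\partial B(h,\rho)}(\Phi^0_\zeta+r)\,\ell\cdot n=O(\rho^d|\ell||\zeta|)$.
\end{proof}

\section{Design of the impulses. Proof of Proposition~\ref{loop}}\label{sec-loop}

By compactness, it suffices to treat a sequence $\rho\to0$ and configurations $b_\rho=(q_\rho,h_\rho)\in\B$ with $q_\rho\to\bar q$, and to obtain the conclusion far enough along the sequence.

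\subsection{The points to be visited}

For $x\in\partial\So(\bar q)$, define $\nu(x)\in\mathfrak r^*$ by $\nu(x)\cdot\zeta=\zeta(x)\cdot n(x)$. The convex cone generated by these covectors is $\mathfrak r^*$. Otherwise some $\zeta\neq0$ would satisfy $\zeta\cdot n\geq0$ on $\partial\So(\bar q)$. Since $\div\zeta=0$, it would be tangent to the boundary of each solid, which contradicts \eqref{nosym}.

Choose finitely many points whose covectors positively span $\mathfrak r^*$, and list them twice, as $x_1,\dots,x_J$. Choose distinct times $t_j$, close to $1/3$ for the first copy and close to $2/3$ for the second. Positive spanning is an open condition, so the vectors $\big((1-t_j)\nu(x_j),\nu(x_j)\big)$ positively span $\mathfrak r^*\times\mathfrak r^*$. Therefore the linear map
$$\Lambda(\lambda)=-c(3)\sum_j\lambda_j\big((1-t_j)\nu(x_j),\ \nu(x_j)\big)$$
is onto, and it vanishes at some $\lambda^*$ with positive entries.

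We regard the points $x_j$ as attached to the solids, placed at $q_\rho$. Let $I_j\subset(0,1)$ be disjoint closed intervals centered at $t_j$. Choose smooth paths $\bar h_\rho$ on $[0,1]$, with uniformly bounded speed and at distance at least $2\rho$ from $\partial\Omega_{q_\rho}$, such that:
\begin{itemize}
\item $\bar h_\rho=h_\rho$ near $t=0$ and $t=1$, and $\bar h_\rho=x_j-3\rho\,n(x_j)$ on $I_j$;
\item for each fixed $t$, either $\bar h_\rho'(t)=0$ for all $\rho$, or $\bar h_\rho(t)$ stays away from $\partial\Omega_{q_\rho}$ as $\rho\to0$.
\end{itemize}
It suffices to leave and approach the boundary along normals, and to travel in between at a fixed distance from it.

Let $\chi_j\in C_c^\infty(I_j)$ be even about $t_j$, with $\int\chi_j^2=2$. For $\lambda\in(0,1]^J$, we use the control
\begin{equation}\label{vib}
h(t)=\bar h_\rho(t)+\sum_j\sqrt{\lambda_j}\,\rho^2\chi_j(t)\sin(t/\rho^2)\,n(x_j).
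\end{equation}

\subsection{The effect of a round trip}

Start from $(q,p)=(q_\rho,0)$. As long as no point of a free solid has moved by more than $\rho/2$, Lemma~\ref{suction} applies. Since $h'$ is bounded and $\partial_n\Phi_{h'}=0$ on $\partial\So$, equation \eqref{ode} gives
\begin{equation}\label{approx}
p'\cdot\zeta=-\frac12\int_{\partial\So}|\nabla\Phi_{h'}|^2\,\zeta\cdot n\,d\sigma+O\big(|\xi|^2+\rho^{(d-1)/2}|\xi|\big)|\zeta|,\qquad\xi=\mathcal M^{-1}p+O(\rho^d).
\end{equation}
Outside the intervals $I_j$, the time integral of the first term is $o(\rho^{d-1})$, by dominated convergence. On the $I_j$ it is $O(|\lambda|\rho^{d-1})$. A continuity argument yields
$$|p|+|\xi|\leq\rho^{d-1}\big(C|\lambda|+o(1)\big).$$
For small $|\lambda|$ and small $\rho$, the solids thus move by less than $\rho/2$, and the solution exists on $[0,1]$. On $I_j$, the height of the stirrer in units of $\rho$ is $3+O(|\lambda|)+o(1)$, and
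$$|h'|^2=\lambda_j\chi_j^2\cos^2(t/\rho^2)+O(\rho^2).$$

Write $q=\exp(y)q_\rho$ with $y\in\mathfrak r$, so that $y'=\xi+O(|y||\xi|)$. Integrating \eqref{approx} twice and using Lemma~\ref{suction}(i), we find
\begin{equation}\label{end}
\rho^{1-d}\big(\mathcal M^0(\bar q)\,y(1),\ p(1)\big)=\Lambda(\lambda)+R_\rho(\lambda),\qquad\limsup_{\rho\to0}\sup_{|\lambda|\leq\sigma}|R_\rho(\lambda)|=o(\sigma)\quad\text{as }\sigma\to0.
\end{equation}

\subsection{End of the proof}

Let $S$ be a right inverse of $\Lambda$. Fix $r>0$ such that $\lambda^*+Sz$ has positive entries for $|z|\leq r$. Put $\lambda=\sigma(\lambda^*+Sz)$, and let $\mathcal E(z)$ be the left-hand side of \eqref{end} divided by $\sigma$. Taking first $\sigma$ and then $\rho$ small, we obtain $|\mathcal E(z)-z|\leq r/4$ for $|z|\leq r$.

Now fix $\rho$. By Brouwer's theorem, the final states $(q,p)(1)$ cover a neighborhood of $(q_\rho,0)$. If the initial state is changed slightly, we still have $|\mathcal E(z)-z|\leq r/2$. So every state in some neighborhood of $(q_\rho,0)$ can also be driven exactly to $(q_\rho,0)$.

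By Sard's theorem, there is a regular value of $z\mapsto(q,p)(1)$ in both neighborhoods. We reach it from $(q_\rho,0)$ by a solution which is regular, because \eqref{vib} is affine in the parameters $\sqrt{\lambda_j}$. We then return to $(q_\rho,0)$. This is a regular maneuver from $b_\rho$ to itself. Following it by its time reversal gives a regular maneuver whose transport is the identity. \qed

\section{Stirring with the solids held fixed. Proof of Proposition~\ref{stir}}\label{sec-stir}

\subsection{A density criterion}

Let $M\subset\R^d$ be a bounded connected smooth domain. Let $G$ be a group of volume-preserving diffeomorphisms of $\overline M$, closed in the $C^\infty$ topology. Set
$$\g=\{X\in\X(M):\ e^{tX}\in G\text{ for all }t\},\qquad\g_x=\{X\in\g:\ X(x)=0\}.$$

If $\chi_s$ is a smooth path in $G$ with $\chi_0=\id$, then $X=\partial_s\chi_s|_{s=0}$ belongs to $\g$. Indeed, $(\chi_{t/k})^k$ is the time-$t$ flow of a piecewise smooth time-dependent field which tends to $X$ in $C^\infty$, uniformly in time. Applying this to products of flows shows that $\g$ is a vector space. It is closed and invariant under $G$, so it is a Lie algebra. By piecewise constant approximation, time-dependent fields with values in $\g$ have their flows in $G$.

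For a field $X$ tangent to $\partial M$ and a point $x$ near $\partial M$, the \emph{reduced value} of $X$ at $x$ is the pair formed by its tangential component and by its normal component divided by the distance to $\partial M$. It is a vector in a $d$-dimensional space, and it extends smoothly to $\partial M$. Away from the boundary, the reduced value is just $X(x)$. Fields whose reduced values at $x$ form a basis generate, near $x$ and over the smooth functions, all the fields tangent to $\partial M$, and conversely. This property is therefore invariant under diffeomorphisms.

\begin{proposition}\label{crit}
Assume the following.
\begin{enumerate}[(H1)]
\item At each $y\in M$, every $2$-jet of a divergence-free field is the $2$-jet of an element of $\g$.
\item If $x,y\in M$ are distinct, then $\g_x\neq\g_y$.
\item At each $x\in\partial M$, the reduced values of the elements of $\g$ span the whole space.
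\end{enumerate}
Then $\X_c(M)\subset\g$, and hence $\D(M)\subset G$.
\end{proposition}

This criterion, in the spirit of the Stone--Weierstrass theorem, is proved in Section~\ref{sec-dens}. Unlike the theorem of Agrachev and Caponigro \cite{AC}, it does not assume that the fields may be multiplied by functions. For a related density problem on the torus, see \cite{AK}.

We again take $\rho$ as the unit of length and fix the container $D=\rho^{-1}\Omega_q$. Write $\F(h)$ for the fluid domain and $\Phi_i=\Phi_{e_i}$. The positions of height larger than $2$ form a connected set $Q$ if $\rho$ is small. Let $G(h)$ be the closure of the group of transports along loops in $Q$ based at $h$, and let $\g(h)$ be its Lie algebra. Transport along a path conjugates these groups. We have to check (H1)--(H3) for $\g(h)$.

The joint motion of the stirrer and of one particle is governed by the fields
$$Z_i=\partial_{h_i}+\nabla\Phi_i(h,x)\cdot\nabla_x,\qquad1\leq i\leq d.$$
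They are divergence free and tangent to the boundary of $\{(h,x):x\in\overline{\F(h)}\}$. Their iterated brackets of length at least two have no $h$-component. They restrict to elements of $\X(\F(h))$, whose span is denoted by $\mathfrak l(h)$. We have
\begin{equation}\label{lg}
\mathfrak l(h)\subset\g(h).
\end{equation}
For $[Z_i,Z_j]$, differentiate the transport around a coordinate rectangle with respect to one side, and then with respect to the other. If a bracket $W$ belongs to $\g(h)$ for every $h$, pull $W(h+te_i)$ back to $\F(h)$ by the transport and differentiate in $t$. This gives $[Z_i,W](h)\in\g(h)$.

We say that $(h,x)$ is \emph{spanning} if the reduced values of $\mathfrak l(h)$ at $x$ span the whole space. This makes sense in every container and in $\R^d$. Each bracket is a polynomial without constant term in the derivatives of the $\nabla\Phi_i$. By Lemma~\ref{conv}, the brackets converge with the containers and are uniformly small far from the stirrer. In particular, being spanning is stable under this convergence.

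\subsection{A ball in the whole space}

In $\R^d$, use the position relative to $h$, and let $r=|x|$. Then $\Phi_i=-x_i/((d-1)r^d)$ and $Z_i=\partial_{h_i}+V_i$, where
$$V_i=-\Big(1+\frac{r^{-d}}{d-1}\Big)e_i+\frac d{d-1}\,\frac{x_i\,x}{r^{d+2}},\qquad V_i\cdot x=-(1-r^{-d})\,x_i.$$
Put $R_{ij}=x_ie_j-x_je_i$. A direct computation gives, for any radial function $P$,
\begin{gather}
[V_i,V_j]=\Big(\frac d{d-1}\Big)^2r^{-2d-2}R_{ij},\label{br1}\\
[PR_{12},V_1]=-PV_2-(V_1\cdot\nabla P)R_{12},\qquad[PR_{12},V_2]=PV_1-(V_2\cdot\nabla P)R_{12}.\label{br2}
\end{gather}
The Lie algebra $\mathfrak l$ is invariant under rotations and under brackets with the $V_i$.

\begin{lemma}\label{ext}
In $\R^d$, every point with $|x|\geq1$ is spanning. At $y=2e_1$, $\mathfrak l$ realizes all divergence-free $2$-jets. For each $x\neq y$ with $|x|\geq1$, some $X\in\mathfrak l$ satisfies $X(y)=0$ and $X(x)\neq0$.
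\end{lemma}

\begin{proof}
At $re_1$, the fields \eqref{br1} give the tangential directions. The second field in \eqref{br2}, with $P=r^{-2d-2}$, equals $-P(1-r^{-d})e_1$ there. Its normal component divided by $r-1$ does not vanish, even at $r=1$. This proves the first claim.

Let $\mathcal P$ be the space of radial functions $P$ such that all the $PR_{ij}$ belong to $\mathfrak l$. For $d=3$, bracketing the fields \eqref{br1} with each other shows that $\mathcal P$ contains $r^{-8k}$ for all $k\geq1$.

For $d=2$, use the coordinates $I=r^2/2$ and $\theta$, and let a prime denote $\partial_I$. Complex combinations of the $V_i$ have the stream functions $we^{\pm i\theta}$, where $w=r-1/r$. We have $\{Fe^{i\theta},we^{-i\theta}\}=-i(Fw)'$ for radial $F$, and $(w^2)''=8r^{-6}$. Hence the bracket with $(w^2)'$ multiplies $Fe^{i\theta}$ by $8ir^{-6}$, and $\mathcal P$ contains $(r^{-6k}w^2)''$ for all $k\geq0$. Each of these functions equals $8$ at $r=1$.

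In both dimensions, polynomial interpolation now gives two facts. The elements of $\mathcal P$ have arbitrary finite jets at $r=2$. For each $r_1\geq1$ different from $2$, one of them vanishes at $2$ and not at $r_1$.

By \eqref{br2}, $\mathfrak l$ contains a field with the same $1$-jet along the sphere $r=2$ as
$$Y=V_2+\frac12\Big(1+\frac{2^{-d}}{d-1}\Big)R_{12}.$$
We have $Y(y)=0$ and $\nabla Y(y)=-\frac12(1-2^{-d})E_{12}+cE_{21}$ for some number $c$, where the $E_{ij}$ are the elementary matrices. If $P$ has a simple zero at $2$, the gradient of $PR_{12}$ at $y$ is a nonzero multiple of $E_{21}$. So the linear parts of the elements of $\mathfrak l$ vanishing at $y$ include all the $E_{1j}$ and $E_{j1}$ with $j\geq2$, which generate $\mathfrak{sl}_d$. If $P$ has a double zero, $PR_{12}$ has a nonzero quadratic leading term. The divergence-free homogeneous polynomial fields of any given degree form an irreducible representation of $\mathfrak{sl}_d$. Thus we obtain all the $2$-jets.

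If $|x|\neq2$, a field $PR_{ij}$ separates $x$ from $y$ as required. If $|x|=2$, we may rotate about $e_1$ so that $x$ lies in the plane of $e_1$ and $e_2$. Then $Y(x)\cdot x\neq0$ when $x_2\neq0$, and $Y(-y)=2V_2(y)\neq0$.
\end{proof}

\begin{lemma}\label{high}
There is $K>2$ such that the following holds in every container whenever the height of $h$ is at least $K$. We put $y=h+2e_1$.
\begin{enumerate}[(i)]
\item If $1\leq|x-h|\leq2$, then $(h,x)$ is spanning.
\item If $|x-h|\geq2$, then $|\nabla\Phi_\ell(h,x)|\leq|\ell|/2$.
\item $\mathfrak l(h)$ realizes all divergence-free $2$-jets at $y$.
\item For each $x\in\F(h)\setminus\{y\}$, there is $X\in\mathfrak l(h)$ with $X(y)=0$ such that either $X(x)\neq0$, or $\nabla X(x)$ is not conjugate to $\nabla X(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a sequence with $h=0$ and heights tending to infinity. Properties (i)--(iii) eventually hold by Lemmas~\ref{conv} and~\ref{ext}, since $|\nabla\Phi_\ell|\leq r^{-d}|\ell|$ in $\R^d$.

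Suppose that (iv) fails at points $x_j$, and pass to a subsequence. If $x_j\to x\neq y$, take the combination of brackets given by Lemma~\ref{ext}, and correct its coefficients by $o(1)$ so that it vanishes at $y$. It does not vanish at $x_j$. In the remaining cases, fix an invertible $A\in\mathfrak{sl}_d$. Take combinations $X_j$ of a fixed finite set of brackets, with bounded coefficients, such that $X_j(y)=0$ and $\nabla X_j(y)=A$. If $x_j\to y$, then $X_j(x_j)\neq0$ for large $j$. If $|x_j|\to\infty$, then $\nabla X_j(x_j)\to0$, so this matrix is not conjugate to $A$. Each case is a contradiction.
\end{proof}

\subsection{A ball near a flat wall}

We say that $(h,x)$ is \emph{good} if some motion of the stirrer, at height larger than $2$, carries it to a spanning pair. The set of good pairs is open and invariant under transport.

\begin{lemma}\label{flat}
There is $a\geq K$ such that, in a half-space, every pair $(h,x)$ in which $h$ has height $a$ is good.
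\end{lemma}

\begin{proof}
Let the container be $\{x_d>0\}$ and write $x=(x',x_d)$. The added mass in a horizontal direction is
$$\mu(h_d)=\int_{\F(h)}|\nabla\Phi_1|^2=\max_\chi\Big(2\int_{\partial B(h,1)}\chi\,n_1-\int_{\F(h)}|\nabla\chi|^2\Big).$$
Testing with the potential of the ball in $\R^d$ shows that $\mu$ is strictly larger than the added mass $\mu_\infty$ in $\R^d$. By the convergence of the energies in the proof of Lemma~\ref{conv}, $\mu(h_d)\to\mu_\infty$ as $h_d\to\infty$. So we can fix $a\geq K$ with $\mu'(a)\neq0$.

Reflect the potentials evenly across the wall and expand them at infinity. They have zero flux. Let $E$ be defined by $\nabla E=x/|x|^d$. By symmetry, for $h'=0$ and up to constants,
$$\Phi_j=-c_d\big(\mu(h_d)+|B(0,1)|\big)\partial_jE+O(|x|^{-d})\quad(j<d),\qquad\Phi_d=O(|x|^{-d}).$$
The coefficient, with $c_d=2/|\mathbb S^{d-1}|$, comes from Green's identity for $\Phi_j$ and $x_j$. These expansions may be differentiated in $x$ and $h_d$. Moreover $\partial_{h_j}=-\partial_{x_j}$ for $j<d$, by translation invariance.

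Start from $[Z_d,Z_j]$ and take further brackets with $Z_1,\dots,Z_{d-1}$. For each horizontal multi-index $\alpha\neq0$, we obtain at $h=(0,a)$ a bracket
\begin{equation}\label{far}
W_\alpha=\pm c_d\,\mu'(a)\,\nabla\partial^\alpha E+O(|x|^{-d-|\alpha|}).
\end{equation}
The gradient of the remainder is $O(|x|^{-d-|\alpha|-1})$, and its last component is odd in $x_d$.

Here we take $(W',W_d/x_d)$ as the reduced value in the whole half-space. The reduced value of $\nabla\partial^\alpha E$ is $\partial^\alpha\big(|x|^{-d}(x',1)\big)$. These vectors span $\R^d$ at every point $x\neq0$ with $x_d\geq0$. Indeed, if $(\gamma',\gamma_d)$ is orthogonal to all of them, the analytic function $x'\mapsto(\gamma'\cdot x'+\gamma_d)|x|^{-d}$ is constant on an unbounded component of its domain. It tends to zero at infinity, so $\gamma=0$.

By compactness, finitely many $\alpha$ suffice on the closed unit hemisphere. Multiply the horizontal components of the reduced value of $W_\alpha$ by $|x|^{d+|\alpha|-1}$, and the last one by $|x|^{d+|\alpha|}$. By homogeneity and \eqref{far}, we recover these vectors at $x/|x|$, up to the factor $\pm c_d\mu'(a)$ and an error $O(1/|x|)$. Hence $(h,x)$ is spanning when $|x-h|$ is large.

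Finally, start from any particle and move the stirrer along a horizontal line at unit speed. If the particle is at some time within distance $2$ of $h$, we use Lemma~\ref{high}(i). If not, its speed never exceeds $1/2$, so $|x-h|\to\infty$.
\end{proof}

\subsection{End of the proof}

We claim that, for small $\rho$, all the pairs $(h,x)$ with $h\in Q$ and $x\in\overline{\F(h)}$ are good.

Let $Q_a$ be the set of positions of height at least $a$. For small $\rho$, it is a compact connected manifold with boundary. Let $\mathrm d$ be its length distance. Let $\mathsf r:\overline D\to Q_a$ be the retraction along the normals to the wall. It multiplies the lengths of curves by at most $1+O(\rho)$.

If there are bad pairs, those with $h\in Q_a$ form a nonempty compact set, by invariance. Choose one which minimizes $L=\mathrm d(h,\mathsf r(x))$. Suppose that $L>0$, and move the stirrer to $\mathsf r(x)$ along a path in $Q_a$ of length at most $3L/2$. The pair remains bad. By Lemma~\ref{high}(i) and (ii), the particle travels a length at most $3L/4$. The new value of $\mathrm d(h,\mathsf r(x))$ is at most $(1+O(\rho))3L/4<L$, a contradiction.

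Hence $h=\mathsf r(x)$, which means that $h$ has height $a$ and $|x-h|\leq a$. If this happened along a sequence $\rho\to0$, with arbitrary $q\in\mathcal Q_\delta$, a subsequence of these pairs would converge to a pair in a half-space. By Lemma~\ref{flat}, a finite motion carries the limit to a spanning pair. By Lemma~\ref{conv}, the same motion does so far along the sequence. This proves the claim.

The claim and \eqref{lg} give (H3). By the Chow--Rashevskii theorem, the orbit under the $Z_i$ of an interior spanning pair is open. So all the orbits in the connected set $\{(h,x):h\in Q,\ x\in\F(h)\}$ are open, and there is only one. In checking (H1) and (H2), we may thus assume that $h$ has height at least $K$ and that $y=h+2e_1$.

Then (H1) is Lemma~\ref{high}(iii). If $\g_x=\g_y$ and $X$ belongs to this subalgebra, both $-\nabla X(x)$ and $-\nabla X(y)$ represent the action of $\operatorname{ad}X$ on $\g/\g_y$. These matrices are therefore conjugate, and Lemma~\ref{high}(iv) forces $x=y$. Proposition~\ref{stir} now follows from Proposition~\ref{crit}. \qed

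\section{From pointwise conditions to density. Proof of Proposition~\ref{crit}}\label{sec-dens}

We use the standard calculus of pseudodifferential operators on an open set, with symbols in $S^\mu=S^\mu_{1,0}$, see \cite[Section 18.1]{Hor}. All symbol estimates are locally uniform in $x$. The idea of recognizing such operators by their commutators goes back to Beals \cite{Beals}. Our argument on the kernel follows the treatment of conormal distributions in \cite[Section 18.2]{Hor}.

\subsection{The action on pairs of points}

Fix $y\in M$ and take it as the origin. Let $\mathfrak s_k$ be the space of divergence-free homogeneous polynomial fields of degree $k$. The leading terms at $y$ of the elements of $\g$ form a graded Lie algebra, which contains $\mathfrak s_0$, $\mathfrak s_1$ and $\mathfrak s_2$ by (H1). Each $\mathfrak s_k$ is irreducible under $\mathfrak s_1=\mathfrak{sl}_d$, and $[x_2^2e_1,x_1^ke_2]\neq0$. By induction,
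\begin{equation}\label{jets}
\text{every nonzero element of every }\mathfrak s_k\text{ is the leading term of an element of }\g.
\end{equation}

For $X\in\g$, let $\widetilde X=X(x)\cdot\nabla_x+X(y)\cdot\nabla_y$. Let $\mathcal V$ be the module of vector fields on $\overline M\times M$ which are locally combinations of the $\widetilde X$ with smooth coefficients.

\begin{lemma}\label{pairs}
Away from the diagonal, $\mathcal V$ contains the $\partial_{y_j}$. Near the diagonal, in the coordinates $(x,z)$ with $z=y-x$, it contains the $\partial_{x_j}$ and the fields $Az\cdot\nabla_z$ with $A\in\mathfrak{sl}_d$.
\end{lemma}

\begin{proof}
Let $x_0\in\overline M$ and $y_0\in M$ be distinct. The fields whose reduced value at $x_0$ vanishes form a subalgebra $\mathfrak h\subset\g$ of codimension $d$.

We first show that $\mathfrak h\not\subset\g_{y_0}$. Otherwise the two would be equal. For $x_0\in M$ this contradicts (H2). For $x_0\in\partial M$, (H3) shows that $\mathfrak h$ is an ideal of codimension one in $\g_{x_0}$. But (H1) shows that $\g_{y_0}$ is its own normalizer, which is again a contradiction.

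Choose linear coordinates centered at $y_0$ such that $X(y_0)=e_1$ for some $X\in\mathfrak h$. Since $\mathfrak h$ has finite codimension, \eqref{jets} shows that it realizes all of $\mathfrak s_k$ for large $k$. Applying $(\operatorname{ad}X)^k$ to a field with leading term $x_1^ke_j$, $j\neq1$, gives the value $k!\,e_j$. So there are $Y_1,\dots,Y_d\in\mathfrak h$ which are independent at $y_0$.

Let $X_1,\dots,X_d\in\g$ have independent reduced values at $x_0$. Near $x_0$ we have $Y_j=\sum_ic_{ji}X_i$, with smooth coefficients vanishing at $x_0$. The fields
$$\widetilde Y_j-\sum_ic_{ji}(x)\widetilde X_i=\Big(Y_j(y)-\sum_ic_{ji}(x)X_i(y)\Big)\cdot\nabla_y$$
are independent at $(x_0,y_0)$. This proves the first claim.

Near the diagonal, $\widetilde X=X(x)\cdot\nabla_x+\big(\nabla X(x)z+O(|z|^2)\big)\cdot\nabla_z$. Each field $z_iz_j\partial_{z_k}$ is a combination of traceless linear fields with coefficients vanishing at $z=0$. This is clear unless $i=j=k$. In that case, for $l\neq i$,
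$$z_i^2\partial_{z_i}=z_i(z_i\partial_{z_i}-z_l\partial_{z_l})+z_l(z_i\partial_{z_l}).$$
Take elements of $\g$ whose $1$-jets at $x_0\in M$ form a basis of $\R^d\times\mathfrak{sl}_d$. The corresponding $\widetilde X$ are obtained from the $\partial_{x_j}$ and a basis of traceless linear fields by a smooth matrix which is invertible at $(x_0,0)$. We invert this matrix.
\end{proof}

\subsection{The projection onto the Lie algebra}

Fix an integer $s\geq1$. Let $H^s=H^s(M;\mathbb C^d)$, with the product $\langle v,w\rangle_s=\sum_{|\alpha|\leq s}\int_M\partial^\alpha v\cdot\overline{\partial^\alpha w}$. Let $\mathcal N$ be the closed complex span of $\g$, and let $\Pi$ be the orthogonal projection onto $\mathcal N$.

For $X_1,\dots,X_k\in\g$ and $t\in\R^k$, the operator $U_t=(e^{t_1X_1})^*\cdots(e^{t_kX_k})^*$ preserves $\mathcal N$. Hence $U_t\Pi U_t^{-1}$ is the projection onto $\mathcal N$ which is orthogonal for the product $\langle U_t^{-1}v,U_t^{-1}w\rangle_s$. After a change of variables, this product is an integral of derivatives of $v$ and $w$ of order at most $s$, with coefficients smooth in $(t,x)$. So it equals $\langle A_tv,w\rangle_s$, where $A_t$ is positive, invertible and smooth in operator norm. Therefore
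$$U_t\Pi U_t^{-1}=(\Pi A_t|_{\mathcal N})^{-1}\Pi A_t$$
is smooth in operator norm.

Differentiating at $t=0$, we see that all the iterated commutators of $\Pi$ with the operators $\mathcal L_X=X\cdot\nabla-\nabla X$, $X\in\g$, extend from $C_c^\infty(M)$ to bounded operators on $H^s$. We write $C_X$ for the derivative which extends $[\mathcal L_X,\Pi]$. It takes values in $\mathcal N$, so
\begin{equation}\label{rel}
\Pi^2=\Pi,\qquad\Pi C_X=C_X,\qquad\div\circ\,\Pi=0.
\end{equation}

\begin{lemma}\label{pdo}
The restriction of $\Pi$ to $C_c^\infty(M)$ is a pseudodifferential operator of finite order on $M$. If $\chi,\chi'\in C_c^\infty(M)$ and $\chi'=1$ near the support of $\chi$, then for all $k$,
\begin{equation}\label{off}
\|(1-\chi')\Pi\chi v\|_{H^s}+\|(1-\chi')C_X\chi v\|_{H^s}\leq C_k\|v\|_{H^{-k}(\R^d)}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\sigma=s+d$. Let $\mathcal K$ be the space of matrix distributions $\kappa(x,y)$ such that $\chi(y)\kappa$ belongs to $H^s(M_x;H^{-\sigma}(\R^d_y))$ for every $\chi\in C_c^\infty(M)$. It is a module over $C^\infty(\overline M\times M)$. It contains the kernel of every bounded operator on $H^s$, since multiplication by $\chi$ is Hilbert--Schmidt from $H^\sigma(\R^d)$ to $H^s$.

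As $\div X=0$, commutation with $\mathcal L_X$ acts on kernels as $\widetilde X$ plus terms of order zero. By induction, the kernels $\kappa$ of $\Pi$ and of $C_X$ remain locally in $\mathcal K$ when we apply any number of fields of $\mathcal V$.

By Lemma~\ref{pairs}, away from the diagonal they are smooth in $y$ with values in $H^s_x$, up to $\partial M$ in $x$. This gives \eqref{off}. For interior $x$ we may exchange the roles of the variables in that lemma. So the kernels are smooth on $M\times M$ away from the diagonal.

Near the diagonal, let $\kappa_0(x,z)$ be the kernel multiplied by a cutoff function. It remains in $H^{-\sigma}(\R^{2d})$ under any number of the fields $\partial_{x_j}$ and $Az\cdot\nabla_z$. Set $a(x,\eta)=\int\kappa_0(x,z)e^{iz\cdot\eta}dz$. Then $a$ remains in $\langle\eta\rangle^\sigma L^2$ under any number of the fields $\partial_{x_j}$ and $A\eta\cdot\nabla_\eta$, $A\in\mathfrak{sl}_d$. These fields span the tangent space for $\eta\neq0$, and they are invariant under dilations in $\eta$. The Sobolev embedding on dyadic shells gives $a\in S^\sigma$.
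\end{proof}

\subsection{The symbol of the projection}

A pseudodifferential operator which maps $H^{-k}_{\rm comp}$ to $H^s_{\rm loc}$ for every $k$ is smoothing. By \eqref{off}, the identities \eqref{rel} therefore hold in the calculus, modulo smoothing operators. The self-adjointness of $\Pi$ gives $J\Pi=\Pi^*J$, where $J=\sum_{|\alpha|\leq s}(-1)^{|\alpha|}\partial^{2\alpha}$ and $\Pi^*$ is the formal $L^2$ adjoint.

Let $a(x,\eta)$ be the full symbol of $\Pi$. If $a\in S^\mu$ with $\mu>0$, we obtain
$$a-a^*\in S^{\mu-1},\qquad a^2-a\in S^{2\mu-1}.$$
So $|a|^2\leq C(|a|+|\eta|^{2\mu-1})$, and $|a|\leq C(1+|\eta|^{\mu-1/2})$. By interpolation on dyadic shells, a symbol of finite order which is $O(|\eta|^\nu)$ belongs to $S^{\nu'}$ for every $\nu'>\nu$. Iterating, we find that $a\in S^\eps$ for every $\eps>0$, and that $a$ is bounded.

Let $p_\perp(\eta)$ be the orthogonal projection onto $\eta^\perp$.

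\begin{lemma}\label{dicho}
As $|\eta|\to\infty$, either $a\to0$ or $a-p_\perp\to0$, locally uniformly on $M$.
\end{lemma}

\begin{proof}
Suppose that $x_j\to x\in M$, $|\eta_j|\to\infty$, $\eta_j/|\eta_j|\to\eta$ and $a(x_j,\eta_j)\to a_\infty$. Then $a_\infty$ is an orthogonal projection. Its range lies in $\eta^\perp$, since $\div\circ\,\Pi=0$.

Modulo $S^{-1+\eps}$, the symbol of $C_X$ is
$$X\cdot\nabla_xa-\big((\nabla X)^T\eta\big)\cdot\nabla_\eta a-[\nabla X,a].$$
Let $A\in\mathfrak{sl}_d$ satisfy $A^T\eta=0$, and choose traceless $A_j\to A$ with $A_j^T\eta_j=0$. By (H1), there is a bounded sequence $X_j$ in a finite-dimensional subspace of $\g$ such that $X_j(x_j)=0$ and $\nabla X_j(x_j)=A_j$. Evaluating the symbol of $(1-\Pi)C_{X_j}=0$ at $(x_j,\eta_j)$, we get $(1-a_\infty)Aa_\infty=0$ in the limit.

These matrices $A$ act irreducibly on the complexification of $\eta^\perp$. So $a_\infty$ is $0$ or $p_\perp(\eta)$. The alternative is the same everywhere, because $a$ is continuous and both $M$ and $\{|\eta|\geq R\}$ are connected.
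\end{proof}

An idempotent $R$ of the calculus, whose symbol $r$ lies in every $S^\eps$ and tends to zero, is smoothing. Indeed, $r-r^2=O(|\eta|^{-1+\eps})$ gives $r=O(|\eta|^{-1+\eps})$. By interpolation $R$ has negative order, and $R=R^k$ modulo smoothing operators for every $k$.

\subsection{End of the proof}

Given orthonormal coordinates centered at a point $y\in M$, use \eqref{jets} to choose $X,Y_k\in\g$ with
$$X=x_1e_1-x_2e_2+O(|x|^2),\qquad Y_k=x_1^ke_2+O(|x|^{k+1}).$$
There is $c$, independent of $k$, such that $(e^{tX})^*$ has norm at most $Ce^{c|t|}$ on $H^s$ and on $H^{s+1}$.

\medskip\noindent{\bf 1.} The first alternative of Lemma~\ref{dicho} is impossible. In that case $\Pi$ is smoothing. With \eqref{off}, this gives $\|\Pi w\|_{H^s}\leq C_l\|w\|_{H^{-l}}$ for all $l$ and all $w$ supported in a fixed compact set. For $v\in\mathcal N$ we have $\langle Jv,w\rangle=\langle v,\Pi w\rangle_s$. As $J$ is elliptic, every interior $C^k$ norm is bounded on $\mathcal N$ by a multiple of the $H^s$ norm. However, $(e^{tX})^*Y_k$ has the leading term $e^{(k+1)t}x_1^ke_2$, and its $H^s$ norm is $O(e^{ct})$. This is a contradiction for $k>c$.

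\medskip\noindent{\bf 2.} So the second alternative holds. Let $P=1-\nabla\Delta^{-1}\div$, where $\Delta^{-1}$ is a properly supported parametrix. We have $P^2=P$ and $P\Pi=\Pi$ in the calculus. Hence $(1-\Pi)P$ is an idempotent whose symbol tends to zero, and it is smoothing. Using \eqref{off} again, we obtain
\begin{equation}\label{smooth}
\|w-\Pi w\|_{H^s}\leq C_l\|w\|_{H^{-l}}
\end{equation}
for all $l$ and all smooth divergence-free $w$ supported in a fixed compact subset of $M$.

Let $\lambda$ be a real continuous linear form on $H^s$ which vanishes on $\g$. Its restriction to $C_c^\infty(M)$ is a distributional $1$-form. Let $\omega$ be the exterior derivative of this form. Apply \eqref{smooth} to $w=(\partial_i\chi)e_j-(\partial_j\chi)e_i$. It follows that $\omega$ is smooth in $M$ and that
\begin{equation}\label{omega}
\|\omega\|_{C^k(K)}\leq C_{k,K}\|\lambda\|_{(H^s)^*}\qquad\text{for all }k\text{ and all compact }K\subset M.
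\end{equation}
This holds for every $s\geq1$.

\medskip\noindent{\bf 3.} The form $\lambda\circ\mathcal L_{Y_k}\circ(e^{-tX})^*$ is continuous on $H^{s+1}$, has norm $O(e^{ct})$ for $t\geq0$, and vanishes on $\g$. By \eqref{omega} with $s+1$ in place of $s$, all the derivatives of $(e^{tX})^*\mathcal L_{Y_k}\omega$ at $y$ are $O(e^{ct})$.

Suppose that $d=3$ and $\omega(y)\neq0$. Choose the coordinates so that $\omega(y)$ is a multiple of $dx_2\wedge dx_3$. The leading term of $\mathcal L_{Y_k}\omega$ is a nonzero multiple of $x_1^{k-1}dx_1\wedge dx_3$. The pull-back multiplies it by $e^{kt}$, which is a contradiction for $k>c$. So $\omega=0$.

Suppose that $d=2$, $\omega=w\,dx_1\wedge dx_2$ and $\nabla w(y)\neq0$. Choose the coordinates so that $\partial_2w(y)\neq0$. The leading term is now a nonzero multiple of $x_1^k\,dx_1\wedge dx_2$, and we reach the same contradiction. So $w$ is constant.

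In both cases $\lambda$ vanishes on $\X_c(M)$. By the Hahn--Banach theorem, $\X_c(M)$ lies in the $H^s$ closure of $\g$ for every $s$. Since $\g$ is closed in $C^\infty(\overline M)$, it contains $\X_c(M)$. \qed

\section{Density of the isovortical fields. Proof of Proposition~\ref{orbit}}\label{sec-orb}

Write $\mathcal H=\mathcal H(M)$ and $\D=\D(M)$. Let $\mathcal O(\alpha)$ be the closure in $\mathcal H$ of the orbit of $[\alpha]$ under $\D$. It is invariant under $\D$. Set
$$\mathcal W=\{\theta\in\mathcal H:\ [\alpha]+\theta\in\mathcal O(\alpha)\text{ for every smooth }\alpha\text{ with }d\alpha\not\equiv0\}.$$
We must show that $\mathcal W=\mathcal H$. The set $\mathcal W$ is closed. It is also stable under addition. Indeed, let $\theta_1,\theta_2\in\mathcal W$ and $[g_j^*\alpha]\to[\alpha]+\theta_1$. Then $[g_j^*\alpha]+\theta_2\in\mathcal O(g_j^*\alpha)=\mathcal O(\alpha)$, and we pass to the limit.

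\subsection{Creating a vortex sheet}

Let $\Sigma$ be a flat open disk with $\overline\Sigma\subset M$. Choose coordinates in which it lies in $\{x_3=0\}$. Let $\vartheta(x_3)$ be a cutoff function with small support, equal to $1$ near $0$. For $A\in C_c^\infty(\Sigma)$, define
$$\sigma_A=-\big[\mathbf 1_{\{x_3>0\}}\,d(A\vartheta)\big]\in\mathcal H.$$
We have $\|\sigma_A\|\leq C\|A\|_{C^1}$, and
\begin{equation}\label{sheet}
\langle\sigma_A,X\rangle=\int_\Sigma A\,X_3\,dx'\qquad\text{for }X\in\X(M).
\end{equation}

Fix a smooth $1$-form $\alpha$. An \emph{admissible loop} is a finite product $\psi_s=\prod_j\exp\big(c_j(s)\nabla^\perp F_j\big)$ of diffeomorphisms of $\Sigma$, with $F_j\in C_c^\infty(\Sigma)$ and $c_j\in C_c^\infty(0,1)$. Let $A_\psi(x')$ be the circulation of $\alpha$ along the closed curve $s\mapsto(\psi_s(x'),0)$.

\begin{lemma}\label{layer}
For every admissible loop, $[\alpha]+\sigma_{A_\psi}\in\mathcal O(\alpha)$.
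\end{lemma}

\begin{proof}
Set $g_\eps(x',x_3)=(\psi_{x_3/\eps}(x'),x_3)$ on $\Sigma\times(0,\eps)$, and $g_\eps=\id$ elsewhere. This map is a product of flows of the fields $-\curl\big(c_j(x_3/\eps)F_j(x')e_3\big)$, so it belongs to $\D$.

Let $a(x',s)=\alpha(\psi_s(x'),0)\cdot\partial_s\psi_s(x')$. The form
$$g_\eps^*\alpha-\alpha-\eps^{-1}a(x',x_3/\eps)\,dx_3$$
is bounded and supported in the layer, so it tends to zero in $L^2$. Put $H(x',s)=\int_0^sa(x',s')\,ds'$. This function vanishes for $s\leq0$ and equals $A_\psi$ for $s\geq1$. By dominated convergence,
$$\eps^{-1}a(x',x_3/\eps)\,dx_3-d\big(H(x',x_3/\eps)\vartheta(x_3)\big)\longrightarrow-\mathbf 1_{\{x_3>0\}}\,d(A_\psi\vartheta)\quad\text{in }L^2.$$
Hence $[g_\eps^*\alpha]\to[\alpha]+\sigma_{A_\psi}$.
\end{proof}

\begin{lemma}\label{strength}
Let $\omega\,dx_1\wedge dx_2$ be the restriction of $d\alpha$ to $\Sigma$, and assume that $\omega\not\equiv0$. Then $[\alpha]+\sigma_A\in\mathcal O(\alpha)$ for every $A\in C_c^\infty(\Sigma)$ with zero mean.
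\end{lemma}

\begin{proof}
Let $\mathcal A$ be the closure in $C^1(\overline\Sigma)$ of the set of the functions $A_\psi$. By Lemma~\ref{layer}, it suffices to show that $A\in\mathcal A$.

Concatenating and reversing loops shows that $\mathcal A$ is an additive group. It is invariant under composition with any $\chi$ in the group generated by the maps $\exp(\nabla^\perp F)$, $F\in C_c^\infty(\Sigma)$. To see this, use the loop $\psi_s\circ\exp(c(s)\nabla^\perp F)$, where $c=1$ on an interval containing the supports of the $c_j$. The contributions of the way out and of the way back cancel.

For the loop $\exp(\eps c_1\nabla^\perp F_1)\circ\exp(\eps c_2\nabla^\perp F_2)$, Stokes' formula gives
$$A_\psi=\eps^2\Big(\int_0^1c_1c_2'\,ds\Big)\,\omega\,\{F_1,F_2\}+O(\eps^3)\quad\text{in }C^1.$$
Repeat this loop $\lfloor\eps^{-2}\rfloor$ times and let $\eps\to0$. It follows that $\mathcal A$ contains the closed linear span of the functions $(\omega\{F_1,F_2\})\circ\chi$.

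Consider a continuous linear form on $C^1(\overline\Sigma)$ which vanishes on this span, and let $T$ be the distribution it defines on $\Sigma$. Taking $F_2$ equal to a coordinate on the support of $F_1$, we see that $\omega\,\chi^*T$ is constant on $\Sigma$ for every $\chi$. Differentiate with respect to $\chi$ along $Y=\nabla^\perp F$. The distribution $\omega\,Y\cdot\nabla(\chi^*T)$ is constant and has compact support, so it is zero. Thus $\nabla(\chi^*T)=0$ on $\{\omega\neq0\}$. The maps $\chi$ act transitively on $\Sigma$, so $T$ is constant. We conclude by the Hahn--Banach theorem.
\end{proof}

\subsection{End of the proof}

We claim that $\sigma_A\in\mathcal W$ for every disk $\Sigma$ as above and every $A\in C_c^\infty(\Sigma)$ with zero mean.

Let $d\alpha\not\equiv0$, and let $\Sigma'$ be a slightly larger concentric disk. The open set $M\setminus\overline\Sigma$ is connected and contains a point where $d\alpha\neq0$. The elements of $\D$ supported in this set act transitively on its frames of volume one, as one sees by cutting off the vector potentials of affine divergence-free fields. So there is $g\in\D$, equal to the identity near $\overline\Sigma$, such that the restriction of $g^*d\alpha$ to $\Sigma'$ is not identically zero. By Lemma~\ref{strength}, $[g^*\alpha]+\sigma_A\in\mathcal O(\alpha)$. Now apply $(g^{-1})^*$, which fixes $\sigma_A$ by \eqref{sheet}. This proves the claim.

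Consequently $\mathcal W$ contains the closed linear span of all these sheets. Let $X\in L^2$ be divergence free, tangent to $\partial M$ and orthogonal to them. Let $e$ and $\tau$ be orthogonal unit vectors, and let $\chi$ be a test function supported in a small ball. On each plane orthogonal to $e$, the function $\partial_\tau\chi$ has zero mean. By \eqref{sheet}, the integral of the corresponding sheets is $[(\partial_\tau\chi)e]$. Hence $\partial_\tau(X\cdot e)=0$.

It follows that $\nabla X$ is a scalar multiple of the identity. Since $\div X=0$, the field $X$ is constant, and since it is tangent to $\partial M$, it is zero. Therefore $\mathcal W=\mathcal H$. \qed

\begin{thebibliography}{99}\small

\bibitem{Agr} A. Agrachev, \emph{Some open problems}, arXiv:1304.2590.

\bibitem{AC} A. Agrachev, M. Caponigro, \emph{Families of vector fields which generate the group of diffeomorphisms}, arXiv:0804.4403.

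\bibitem{AK} A. Agrachev, B. Kazandjian, \emph{Approximate controllability on the group of volume-preserving diffeomorphisms}, arXiv:2601.16939.

\bibitem{AS} A. Agrachev, A. Sarychev, \emph{Controllability of 2D Euler and Navier--Stokes equations by degenerate forcing}, Comm. Math. Phys. 265 (2006), 673--697.

\bibitem{Beals} R. Beals, \emph{Characterization of pseudodifferential operators and applications}, Duke Math. J. 44 (1977), 45--57.

\bibitem{Boy} P. Boyland, \emph{Exponential growth in two-dimensional topological fluid dynamics}, arXiv:1210.2697.

\bibitem{Coron} J.-M. Coron, \emph{On the controllability of 2-D incompressible perfect fluids}, J. Math. Pures Appl. 75 (1996), 155--188.

\bibitem{Darwin} C. Darwin, \emph{Note on hydrodynamics}, Proc. Cambridge Philos. Soc. 49 (1953), 342--354.

\bibitem{Glass} O. Glass, \emph{Exact boundary controllability of 3-D Euler equation}, ESAIM Control Optim. Calc. Var. 5 (2000), 1--44.

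\bibitem{GH2} O. Glass, T. Horsin, \emph{Approximate Lagrangian controllability for the 2-D Euler equation. Application to the control of the shape of vortex patches}, J. Math. Pures Appl. 93 (2010), 61--90.

\bibitem{GH3} O. Glass, T. Horsin, \emph{Prescribing the motion of a set of particles in a 3D perfect fluid}, arXiv:1108.5019.

\bibitem{GKS} O. Glass, J. J. Kolumb\'an, F. Sueur, \emph{External boundary control of the motion of a rigid body immersed in a perfect two-dimensional fluid}, Anal. PDE 13 (2020); arXiv:1707.05093.

\bibitem{GKS2} O. Glass, J. J. Kolumb\'an, F. Sueur, \emph{Remote trajectory tracking of rigid bodies immersed in a 2D perfect incompressible fluid}, arXiv:2007.05235.

\bibitem{GST} O. Glass, F. Sueur, T. Takahashi, \emph{Smoothness of the motion of a rigid body immersed in an incompressible perfect fluid}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012), 1--51.

\bibitem{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.

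\bibitem{HST} J.-G. Houot, J. San Mart\'in, M. Tucsnak, \emph{Existence of solutions for the equations modeling the motion of rigid bodies in an ideal fluid}, J. Funct. Anal. 259 (2010), 2856--2885.

\bibitem{K1} J. J. Kolumb\'an, \emph{Control at a distance of the motion of a rigid body immersed in a two-dimensional viscous incompressible fluid}, arXiv:1807.06885.

\bibitem{K2} J. J. Kolumb\'an, \emph{Remote trajectory tracking of a rigid body in an incompressible fluid at low Reynolds number}, arXiv:2202.13709.

\bibitem{Lamb} H. Lamb, \emph{Hydrodynamics}, sixth edition, Cambridge University Press, 1932.

\bibitem{Ner} H. Nersisyan, \emph{Controllability of 3D incompressible Euler equations by a finite-dimensional external force}, arXiv:0810.3297.

\bibitem{Rod} S. S. Rodrigues, \emph{Approximate controllability for 2D Euler equations}, arXiv:2408.15164.

\bibitem{VKM} J. Vankerschaver, E. Kanso, J. E. Marsden, \emph{The dynamics of a rigid body in potential flow with circulation}, arXiv:1003.0080.

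\end{thebibliography}

\end{document}
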